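\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\OO}{\mathcal O}
\newcommand{\m}{\mathfrak m}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\ida}{\mathfrak a}
\newcommand{\DB}{\underline{\Omega}}
\newcommand{\RG}{\mathrm R\Gamma}
\newcommand{\cdh}{\mathrm{cdh}}
\newcommand{\RZ}{\mathcal Z}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator*{\colim}{colim}

\newtheorem{thm}{\textsc{Theorem}}[section]
\newtheorem{lemma}[thm]{\textsc{Lemma}}
\newtheorem{prop}[thm]{\textsc{Proposition}}
\newtheorem{cor}[thm]{\textsc{Corollary}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{\textsc{Definition}}
\newenvironment{num}{\medskip\refstepcounter{thm}\noindent\textbf{(\thethm)}}{\par\medskip}

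\title{\textsc{Cohomological descent\\ without resolution of singularities}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Introduction}

Deligne extended Hodge theory to singular complex varieties by replacing them with smooth simplicial ones \cite{De}. By the same procedure Du Bois attached to every complex variety $X$ complexes $\DB^j_X$, which take over the role of the sheaves of differential forms \cite{DB}. Guill\'en and Navarro Aznar turned the method into a general criterion for extending a functor from smooth varieties to all varieties \cite{GN}, and Rodr\'iguez Gonz\'alez axiomatized, in simplicial terms, the categories in which such functors take their values \cite{RG}.

These works allow very general targets, but their geometric input is always Hironaka's theorem. It provides the principle on which the subject rests: \emph{a theory with descent for blow-ups is determined by its values on nonsingular varieties}. This is how one proves that the extension is unique, and that it inherits properties such as the K\"unneth formula.

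In this work we prove that principle for quasi-coherent theories satisfying excision, over any perfect field and over $\Z$. No resolution of singularities or local uniformization is assumed. As applications we characterize the Du Bois complex in positive characteristic by axioms, and we prove the K\"unneth formula for the Hodge, de Rham and crystalline cohomology of arbitrary singular varieties, formed in the cdh topology.

\subsection*{Background}

Outside characteristic zero, resolution is known up to dimension three \cite{CP} and has recently been announced in large characteristic \cite{PS}. The usual substitute is de Jong's theorem on alterations \cite{dJ}. However, the degree of an alteration may be divisible by the characteristic $p$. Hence trace arguments say nothing about $p$-torsion theories, and a purely inseparable alteration may kill every form of positive degree.

For this reason the Du Bois complex in characteristic $p$ is defined by means of the cdh topology, whose local rings are the henselian valuation rings \cite{GK}. The cdh sheaves of differential forms were studied by Huber, Kebekus and Kelly \cite{HKK,HK}, who determined their sections and left the main questions on higher cohomology open. Elmanto and Morrow proved the $\mathbb P^1$-bundle formula for cdh-sheafified syntomic cohomology \cite[\S5.2]{EM}. The K\"unneth formula is a problem of a different kind, since both factors are singular: it amounts to computing the cdh cohomology of a tensor product of two valuation rings. To our knowledge it was available only through resolution.

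Valuation rings are known to share several particular properties with regular rings \cite{GR,KST}, and local uniformization would explain all of them at once. Our main theorem is an unconditional cohomological substitute for it.

\subsection*{Main results}

\textbf{a)} Let $\Lambda$ be $\Z$ or a perfect field. A \emph{descent theory} assigns functorially to each $\Lambda$-algebra $A$ a complex of $A$-modules $N(A)$, subject to the following axioms (see \ref{def}).

\noindent\textbf{Continuity:} $N$ is bounded below and commutes with filtered colimits.\\
\textbf{Quasi-coherence:} $N$ commutes with \'etale base change.\\
\textbf{Descent:} $N$ sends abstract blow-up squares to cartesian squares.\\
\textbf{Excision:} if $\p$ is a prime of a valuation ring $V$, the fibre of $N(V)\to N(V/\p)$ is a complex of $V_\p$-modules.

\noindent The theory is \emph{linear} if moreover $N(A)[t]\simeq N(A[t])$. We prove the following ``transfer theorem'' (\ref{transfer}).

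\begin{quote}
\emph{A linear descent theory which vanishes on the regular $\Lambda$-algebras of finite type vanishes on every $\Lambda$-algebra.}
\end{quote}

\textbf{b)} Let $k$ be a perfect field of characteristic $p$, and put $\DB^j(X)=\RG_\cdh(X,\Omega^j)$. These complexes are characterized by the above axioms together with their behaviour under $A\mapsto A[t]$. More precisely, every graded theory $H$ of this kind is $\DB^*\otimes_kH(k)$ (\ref{unique}).

\textbf{c)} For all quasi-compact and quasi-separated $k$-schemes $X$ and $Y$,
$$\bigoplus_{a+b=j}\DB^a(X)\otimes_k\DB^b(Y)\ \simeq\ \DB^j(X\times_kY)\ .$$
For varieties, the same formula holds in de Rham cohomology and in integral crystalline cohomology, formed in the cdh topology (\ref{kunneth}, \ref{crys}).

\medskip
The idea of the proof of a) is the following. It is enough to treat a valuation ring $V$. By de Jong's theorem, a valuation ring $V'$ of an algebraic closure of its fraction field is a colimit of regular rings. We descend from $V'$ to $V$ by flatness rather than by a trace. To this end we write $V'=C/I$, with $C$ ind-smooth over $V$, and deform to the normal cone of $I$. The special fibre is again a colimit of regular rings, and excision shows that any class of $N(V)$ vanishes to every order along $I$. A theorem of Brian\c con--Skoda type, with an exponent that depends only on the dimension, then shows that the class is zero in $N(V)\otimes_VV'$.

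Several ingredients are borrowed. Testing excision on valuation rings is an idea of \cite{BM} and \cite{EHIK}. The dilatations of \ref{deform} are those of N\'eron's desingularization. The Koszul argument of \ref{BS} goes back to Lipman and Teissier \cite{LT}, and appears in derived form in \cite[Theorem 2.2]{MMRS}.

\subsection*{Contents}

\textsc{Section 1} collects the known results that we use. \textsc{Section 2} introduces descent theories and their first properties. \textsc{Section 3} contains the proof of the transfer theorem, and \textsc{Section 4} its applications to the Du Bois complex. The appendix computes the cdh cohomology of differential forms on the affine line over a valuation ring. That computation is close to \cite[\S5.2]{EM}; we include a proof for completeness and claim no novelty for it.

\subsection*{Further research/Open problems}

\textbf{I.} In characteristic zero the Du Bois complexes of a variety have coherent cohomology. We have not been able to prove this in characteristic $p$. In particular, we do not know whether the complexes in c) are finite dimensional when $X$ and $Y$ are proper.

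\textbf{II.} The module structure is used in an essential way. Does the transfer theorem hold for homotopy invariant theories with $p$-torsion coefficients?

\textbf{III.} Our applications are in equal characteristic. It remains to exploit the case $\Lambda=\Z$, for instance for prismatic cohomology.

\section{Preliminaries}

\begin{num}
Throughout, $\Lambda$ is $\Z$ or a perfect field, and \emph{algebra} means commutative $\Lambda$-algebra. Schemes are quasi-compact and quasi-separated. A \emph{regular algebra} is an algebra of finite type which is a regular ring. An algebra $B$ is \emph{ind-regular} if it is a filtered colimit of regular algebras or, equivalently, if every map to $B$ from an algebra of finite type factors through a regular one. Ind-regular algebras are stable under filtered colimits and polynomial extensions.

We write $D(A)$ for the derived $\infty$-category of a ring $A$, with cohomological indexing. Tensor products of complexes are derived, and $M/s$ is the cone of multiplication by $s$ on a complex $M$. If $J\subset A$ is an ideal and $s\in A$ a nonzerodivisor, $A[J/s]$ is the subring of $A[1/s]$ generated by $A$ and $s^{-1}J$.
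\end{num}

\begin{num}\label{RZ}
Let $A$ be a domain. The blow-ups $Y$ of its nonzero finitely generated ideals form a cofiltered system. The limit is the Riemann--Zariski space of $A$. Its points are the valuation rings $V$ of the fraction field that contain $A$, and each $V$ is the colimit of the local rings of the $Y$ at its centres.
\end{num}

\begin{thm}[de Jong]\label{dJ}
A valuation ring $V'$ over $\Lambda$ with algebraically closed fraction field is ind-regular. If it contains a perfect field $k$, it is ind-smooth over $k$.
\end{thm}

\begin{proof}
Let $A\subset V'$ be a subalgebra of finite type. By \cite[4.1 and 8.2]{dJ} there is an alteration $Y\to\Spec A$ with $Y$ regular. The generic point of $\Spec V'$ lifts to $Y$, and by properness so does $\Spec V'$. Over a perfect field, regular algebras are smooth.
\end{proof}

\begin{thm}[Gabber--Ramero, Gabber]\label{GR}\mbox{}\\
\textup{i)} For a local inclusion of valuation rings $V\subset V'$, the cotangent complex $L_{V'/V}$ has $H_i=0$ for $i>1$ and torsion-free $H_1$. Hence its Tor-amplitude lies in homological degrees $0$ and $1$.\\
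\textup{ii)} If $V$ is a valuation ring over a perfect field $k$ of characteristic $p$, then $L_{V/k}\simeq\Omega^1_V$ is flat, and the inverse Cartier maps $\Omega^j_V\to H^j(\Omega^\bullet_V)$ are bijective.
\end{thm}

\noindent The statements on cotangent complexes are in \cite[\S6.5]{GR}, and the Cartier isomorphism is in \cite[Appendix A]{KST}.

\begin{thm}[Quillen {\cite[\S6]{Qu}}]\label{Qu}
Let $I$ be an ideal of a ring $C$ such that $L_{(C/I)/C}[-1]$ is a flat $C/I$-module. Then this module is $I/I^2$, and $\Sym(I/I^2)\simeq\bigoplus_nI^n/I^{n+1}$.
\end{thm}

\begin{proof}
We recall the argument. Resolve $(C,I)$ by a simplicial pair $(Q,J)$, where $Q_n$ is a polynomial ring and $J_n$ is generated by some of the variables. The simplicial ring $R=Q[s][J/s]$ satisfies $R[1/s]\simeq C[s^{\pm1}]$, and $R/s$ is the derived symmetric algebra of $L_{(C/I)/C}[-1]$, which is discrete. So $s$ is bijective on $\pi_iR$ for $i>0$ and injective on $\pi_0R$. It follows that $R\simeq C[s][I/s]$, whose quotient by $s$ is $\bigoplus_nI^n/I^{n+1}$.
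\end{proof}

\section{Descent theories}

An \emph{abstract blow-up square} over $X$ is given by a closed subscheme $Z\subset X$ and a proper map $Y\to X$ which is an isomorphism outside $Z$. We put $E=Y\times_XZ$.

\begin{defn}\label{def}
A \emph{descent theory} is a presheaf of $\OO$-modules on affine $\Lambda$-schemes, that is, a functorial assignment $A\mapsto N(A)\in D(A)$, satisfying the following axioms.

\noindent\textbf{(DT 1) Continuity:} $N$ commutes with filtered colimits, and there is an integer $n$ such that $N(A)\in D^{\geq n}(A)$ for all $A$.

\noindent\textbf{(DT 2) Quasi-coherence:} $N(A)\otimes_AB\to N(B)$ is an equivalence when $A\to B$ is \'etale. Thus $N$ defines a quasi-coherent complex $N_X$ on each $\Lambda$-scheme $X$, and we put $N(X)=\RG(X,N_X)$.

\noindent\textbf{(DT 3) Descent:} $N(X)\simeq N(Y)\times_{N(E)}N(Z)$ for every abstract blow-up square of schemes of finite type.

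\noindent\textbf{(DT 4) Excision:} if $\p$ is a prime of a valuation ring $V$ and $s\in V\setminus\p$, then $s$ acts invertibly on the fibre of $N(V)\to N(V/\p)$.

\noindent We say that $N$ is \emph{linear} if $N(A)\otimes_AA[t]\to N(A[t])$ is an equivalence for all $A$.
\end{defn}

\begin{num}\label{conseq}
Descent theories, and linear ones, are stable under cones. By (DT 2) and (DT 3), a descent theory is a cdh sheaf on schemes of finite type \cite{Vo}.

The blow-up of a finitely generated ideal of $A$ is the limit of the corresponding blow-ups of the subalgebras of finite type of $A$. So, by continuity, (DT 3) holds for the blow-up square of any finitely generated ideal in any algebra, and for all base changes of such squares. In particular $N(A)\simeq N(A/J)$ when $J$ consists of nilpotent elements.

A smooth map is locally an \'etale map to an affine space. Hence a linear theory commutes with smooth, and with ind-smooth, base change.
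\end{num}

\begin{lemma}\label{points}
Let $F$ be a functor from $A$-algebras to $D^{\geq n}(\Z)$ which commutes with filtered colimits, is a Zariski sheaf, and sends the blow-up squares of finitely generated ideals to cartesian squares. Then every nonzero $c\in H^nF(A)$ has nonzero image in $H^nF(V)$, for some valuation ring $V$ of a residue field of $A$ that contains the image of $A$.

Consequently, $F=0$ if $F$ vanishes on valuation rings.
\end{lemma}

\begin{proof}
By Zorn's lemma and continuity, we may replace $A$ by a quotient and assume that $c\neq0$ dies in every proper quotient. Let $Y$ be the blow-up of a nonzero finitely generated ideal $J$. Since $H^{n-1}F(E)=0$, the map
$$H^nF(A)\longrightarrow H^nF(Y)\oplus H^nF(A/J)$$
is injective. So $c|_Y\neq0$. If $J=(f)$, then $Y$ is the spectrum of the quotient of $A$ by its $f$-power torsion. Therefore every $f\neq0$ is a nonzerodivisor, and $A$ is a domain.

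The presheaf $H^nF$ is a Zariski sheaf on $Y$, with stalks $H^nF(\OO_{Y,y})$. The supports of the sections $c|_Y$ are nonempty closed sets, and they form an inverse system. They are compact for the constructible topology, so their limit contains a point. By \ref{RZ} this point is the required valuation ring.

For the last assertion, apply the first one in the least degree where $F$ is nonzero on some $A$-algebra.
\end{proof}

\begin{lemma}\label{excision}
Let $N$ be a descent theory, $\q\subset A$ an ideal and $s\in A$ an element with $s\q=\q$. Then $N(A)/s\to N(A/\q)/s$ is an equivalence.
\end{lemma}

\begin{proof}
By \ref{conseq}, Lemma \ref{points} applies to the functor on $A$-algebras
$$F(B)=\fib\big(N(B)\to N(B/\q B)\big)/s\ .$$
Let $V$ be a valuation ring over $A$. If $\q V=0$, or if $s$ is a unit of $V$, then $F(V)=0$. Otherwise $s$ is a nonzero nonunit and $\q V\subset\bigcap_ns^nV$. So $\p=\sqrt{\q V}$ is a prime which does not contain $s$. Since $N(V/\q V)\simeq N(V/\p)$, (DT 4) gives $F(V)=0$.
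\end{proof}

\section{The transfer theorem}

\begin{thm}[Transfer theorem]\label{transfer}
Let $N$ be a linear descent theory over $\Lambda$. If $N(T)=0$ for every regular algebra $T$, then $N=0$.
\end{thm}

We divide the proof into three lemmas. The first one says that $N$ vanishes along any deformation of an ind-regular algebra.

\begin{lemma}\label{deform}
Let $N$ be a descent theory which vanishes on regular algebras. Let $B$ be an algebra and $s\in B$ a nonzerodivisor such that $B/sB$ is ind-regular. Then $N(B)/s^m=0$ for all $m\geq1$.
\end{lemma}

\begin{proof}
We may assume $m=1$. By continuity, it is enough to see that $N(A)/s\to N(B)/s$ is zero on cohomology for each subalgebra $A\subset B$ of finite type containing $s$. Write $A=P/\ida$, with $P=\Lambda[s,x_1,\ldots,x_r]$.

\emph{Step 1. For each $M\geq0$ the map $P\to B$ factors through a regular algebra $T$ in which $s$ is a nonzerodivisor and $\ida T\subset s^MT$.}

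For $M=0$ take $T=P$. Assume that $T$ has been found for $M$, and write $\ida T=s^M(e_1,\ldots,e_q)$. The $e_i$ map to zero in $B$, because $\ida$ does and $s$ is a nonzerodivisor in $B$. Since $B/sB$ is ind-regular, the map $T/(s,e_1,\ldots,e_q)\to B/sB$ factors through a regular algebra $\overline T$.

Choose a surjection $T[y_1,\ldots,y_l]\to\overline T$, with kernel $J$, and lift the images of the $y_i$ from $B/sB$ to $B$. Then $J$ maps into $sB$, so we obtain a map
$$T'=T[y_1,\ldots,y_l][J/s]\longrightarrow B\ .$$
As $s\in J$, the scheme $\Spec T'$ is open in the blow-up of a regular scheme along a regular centre. Hence $T'$ is regular. Finally $e_i\in J\subset sT'$, so $\ida T'\subset s^{M+1}T'$.

\emph{Step 2.} Put $P_M=P[\ida/s^M]$ and $P_\infty=\bigcup_MP_M=P+\ida[1/s]$. Since $s$ is a nonzerodivisor in $A$, we have $P_\infty/\ida[1/s]=A$. By \ref{excision} and continuity,
$$N(A)/s\ \simeq\ N(P_\infty)/s\ \simeq\ \colim_MN(P_M)/s\ .$$
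By Step 1, each map $P_M\to B$ factors through a regular algebra, on which $N$ vanishes.
\end{proof}

We say that a ring $C$ has \emph{width at most $D$} if each of its finite subsets lies in the image of a map to $C$ from a noetherian ring of dimension at most $D$. This property passes to localizations.

\begin{lemma}\label{presentation}
Let $V$ be a valuation ring over $\Lambda$ whose fraction field $K$ is a residue field of an algebra of finite type. Let $V'$ be a valuation ring of an algebraic closure of $K$ that dominates $V$. Then there is a surjection of $V$-algebras $C\to V'$, with kernel $I$, such that\\
\textup{i)} $C$ is local, ind-smooth over $V$, and of finite width;\\
\textup{ii)} $\bigoplus_nI^n/I^{n+1}$ is ind-regular.
\end{lemma}

\begin{proof}
It is enough to obtain i) without the word ``local'', because we can then localize at the preimage of the maximal ideal of $V'$.

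Suppose first that $V$ contains a field. Let $k$ be $\Lambda$ if $\Lambda$ is a field, and the prime field of $V$ otherwise. Take $C=V\otimes_kV'$. It is ind-smooth over $V$ by \ref{dJ}, and its width is at most $2\operatorname{trdeg}(K/k)$.

Suppose now that $\Lambda=\Z$ and that $V$ has mixed characteristic, and put $d=\operatorname{trdeg}(K/\Q)$. The ring $V'$ is countable. By the proof of \ref{dJ}, it is the union of an increasing sequence of regular local subrings $R_i$, essentially of finite type over $\Z$ and dominated by $V'$. If $\kappa_i$ is the residue field of $R_i$, then
$$\dim_{\kappa_i}(\Omega^1_{R_i/\Z}\otimes\kappa_i)\ \leq\ \dim R_i+\operatorname{trdeg}(\kappa_i/\mathbb F_p)\ \leq\ d+1\ .$$
So $R_i$ is a local ring of an unramified $\Z[x_0,\ldots,x_d]$-algebra. Therefore it is a quotient of a local ring $P_i$ of an \'etale $\Z[x_0,\ldots,x_d]$-algebra \cite[18.4.7]{EGA}.

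Pass to henselizations. As $V'$ is henselian, $V'=\colim R_i^h$. The map $R_i^h\to R_{i+1}^h$ lifts to a map $P_i^h\to P_{i+1}^h$: lift the images of $x_0,\ldots,x_d$ arbitrarily and apply Hensel's lemma. Then $C=V\otimes_\Z\colim P_i^h$ is ind-smooth over $V$, maps onto $V'$, and has width at most $2d+2$.

To see ii), consider the triangle
$$L_{C/V}\otimes_CV'\longrightarrow L_{V'/V}\longrightarrow L_{V'/C}\ .$$
The first term is a flat module in degree zero. By \ref{GR} i), the Tor-amplitude of $L_{V'/C}$ lies in homological degrees $0$ and $1$. Its $H_0$ vanishes, so $L_{V'/C}[-1]$ is a flat module. By \ref{Qu}, $\bigoplus_nI^n/I^{n+1}$ is the symmetric algebra of a flat $V'$-module. By Lazard's theorem it is a filtered colimit of polynomial rings over $V'$, and we conclude by \ref{dJ}.
\end{proof}

The ideal $I$ is not finitely generated in general. What matters in the next lemma is that the exponent does not depend on the number of generators of $J$.

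\begin{lemma}\label{BS}
Let $N$ be a linear descent theory with values in $D^{\geq n}$. Let $(C,\m)$ be a local algebra of width at most $D$, where $D\geq1$, with infinite residue field. Let $J\subset\m$ be a finitely generated ideal and $s$ a variable. Assume that $c\in H^nN(C)$ has zero image in
$$H^nN(C/J)\qquad\text{and in}\qquad H^n\big(N(C[s][J/s])/s^{D+1}\big)\ .$$
Then $c$ has zero image in $H^n(N(C)\otimes_CC/J)$.
\end{lemma}

\begin{proof}
Let $Y$ be the blow-up of $J$. Let $L=J\OO_Y$, an invertible ideal, and let $i:E\to Y$ be the divisor that it defines. Put $F^a=\RG(Y,N_Y\otimes L^a)$ for $a\in\Z$. The inclusions $L^{a+1}\subset L^a$ give $C$-linear maps $F^{a+1}\to F^a$, and $F^0=N(Y)$.

\emph{Step 1. The class $c|_Y$ lifts to $H^nF^{D+1}$.}

Let $X$ be the relative spectrum over $Y$ of $\bigoplus_{a\in\Z}L^as^{-a}$. It is a $\mathbb G_m$-torsor over $Y$, and it maps to $\Spec C[s][J/s]$ over $C[s]$. By linearity $N(X)\simeq\bigoplus_aF^a$, and $s$ acts through the maps $F^{a+1}\to F^a$. Hence
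$$N(X)/s^{D+1}\ \simeq\ \bigoplus_a\cone(F^{a+D+1}\to F^a)\ .$$
The image of $c$ in this complex is zero, and it is the image of $c|_Y$ in the summand $a=0$. So $c|_Y$ has a lift $\gamma\in H^nF^{D+1}$.

\emph{Step 2. There is a $C$-linear map $\alpha:F^1\to N(C)$ which sends the image of $\gamma$ to $c$.}

The map $N_Y\to i_*N_E$ factors through $N_Y\otimes\OO_E=\cone(N_Y\otimes L\to N_Y)$. This gives, together with descent, the $C$-linear maps
$$F^1\to\fib\big(N(Y)\to N(E)\big)\simeq\fib\big(N(C)\to N(C/J)\big)\to N(C)\ .$$
Let $\alpha$ be their composition, and $c'$ the image of $\gamma$ under $F^{D+1}\to F^1\to N(C)$. Then $c'|_Y=c|_Y$, and both $c$ and $c'$ vanish on $C/J$. Since $H^{n-1}N(E)=0$, it follows that $c'=c$.

\emph{Step 3. There are $f_1,\ldots,f_D\in J$ which generate $L$.}

Write $J=J_0C$, where $J_0$ is an ideal of a noetherian local ring $(C_0,\m_0)$ of dimension at most $D$, with a local map to $C$. The ring $\bigoplus_aJ_0^a/\m_0J_0^a$ has dimension at most $D$, because the analytic spread of an ideal is bounded by the dimension. The ring $\bigoplus_aJ^a/\m J^a$ is a quotient of its base change to $C/\m$, so it has dimension at most $D$ as well. By Noether normalization over the infinite field $C/\m$ and Nakayama's lemma, there are $f_1,\ldots,f_D\in J$ with $J^{a+1}=(f_1,\ldots,f_D)J^a$ for large $a$. They generate $L$.

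\emph{Step 4.} Let $K$ be the Koszul complex of $f_1,\ldots,f_D$ over $C$, with terms $K_r=\bigwedge^rC^D$. By Step 3, the subcomplex
$$0\to K_D\otimes L\to\cdots\to K_1\otimes L^D\to L^{D+1}\to0$$
of $K\otimes_CL$ is acyclic. The map $L^{D+1}\to L\to K\otimes_CL$ factors through it, so it is zero in the derived category of $Y$. Tensoring with $N_Y$ and taking sections, we find that $F^{D+1}\to F^1\to K\otimes_CF^1$ is zero.

By Step 2 and the $C$-linearity of $\alpha$, the image of $c$ in $H^n(K\otimes_CN(C))$ vanishes. To finish, note that $C\to C/J$ factors through $K$.
\end{proof}

\begin{proof}[\textbf{Proof of \ref{transfer}}]
Assume that $N\neq0$, and let $n$ be the least integer such that $H^nN(A)\neq0$ for some $A$. By continuity we can take $A$ of finite type. By \ref{points} there are a valuation ring $V$ as in \ref{presentation} and a class $0\neq c\in H^nN(V)$. Choose $V'$ and $C\to V'=C/I$ as in that lemma, with $C$ of width at most $D$ and $D\geq1$. The residue field of $C$ is that of $V'$, which is algebraically closed.

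By \ref{dJ} we have $N(C/I)=0$. In the ring $B=C[s][I/s]$ the variable $s$ is a nonzerodivisor, and $B/sB=\bigoplus_aI^a/I^{a+1}$ is ind-regular. So $N(B)/s^{D+1}=0$ by \ref{deform}.

Now $C/I$ and $B$ are the filtered colimits of the rings $C/J$ and $C[s][J/s]$, where $J$ runs over the finitely generated ideals contained in $I$. Hence, for some $J$, the image of $c$ in $H^nN(C)$ satisfies the hypotheses of \ref{BS}. It follows that $c$ has zero image in
$$H^n(N(C)\otimes_CV')\ =\ H^n(N(V)\otimes_VV')\ =\ H^nN(V)\otimes_VV'\ ,$$
where the first equality holds because $C$ is ind-smooth over $V$. But $V'$ is faithfully flat over $V$, so $c=0$. This is a contradiction.
\end{proof}

\begin{cor}
A morphism of linear descent theories is an equivalence as soon as it is so on regular algebras.
\end{cor}

\begin{proof}
Apply \ref{transfer} to its cone.
\end{proof}

\section{The Du Bois complex in positive characteristic}

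In this section and in the appendix, $\Lambda=k$ is a perfect field of characteristic $p>0$, and differential forms are taken over $k$.

\begin{defn}
For $A$ of finite type, put $\DB^j(A)=\RG_\cdh(\Spec A,\Omega^j)$. Extend $\DB^j$ to all algebras by filtered colimits, and to schemes by Zariski descent. We write $\DB^*=\bigoplus_j\DB^j$. It is a graded algebra over $\Omega^*$.
\end{defn}

\begin{prop}\label{DBtheory}
Each $\DB^j$ is a descent theory. If all local rings of a scheme $X$ are valuation rings, then $\RG(X,\Omega^j)\simeq\DB^j(X)$.
\end{prop}

\begin{proof}
Continuity, Nisnevich descent and (DT 3) hold by construction. Henselian valuation rings are points of the cdh topology \cite{GK}, so $\DB^j$ and $\Omega^j$ agree on them. If the local rings of $X$ are valuation rings, the henselian local rings of all \'etale $X$-schemes are valuation rings too \cite[\S2]{HK}. Thus the second assertion follows by comparing Nisnevich stalks.

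Let $A\to A'$ be \'etale. By what we have just seen, the functor
$$B\mapsto\cone\big(\DB^j(B)\otimes_AA'\to\DB^j(B\otimes_AA')\big)$$
vanishes on the valuation rings over $A$. So it is zero by \ref{points}, and (DT 2) holds.

In (DT 4) the fibre is the submodule $\p\Omega^j_V+d\p\wedge\Omega^{j-1}_V$ of $\Omega^j_V$. It is torsion-free by \ref{GR} ii). It is divisible by $s$, because $\p=s\p$ and $d(sa)=s\,da+a\,ds$ for $a\in\p$.
\end{proof}

\begin{prop}\label{line}
The map $\DB^*(A)\otimes_k\Omega^*_{k[t]}\to\DB^*(A[t])$ is an equivalence for every algebra $A$.
\end{prop}

\begin{proof}
By \ref{points}, applied in each weight to the cone, we may assume that $A$ is a valuation ring. This case is \ref{appendix}.
\end{proof}

It follows from \ref{line} and (DT 2) that $\DB^j(A)\simeq\Omega^j_A$ for smooth $A$. So $\DB^*(X)$ is computed by Du Bois' recipe whenever $X$ has a smooth cdh hypercover.

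\begin{defn}
A \emph{theory of Hodge type} is a presheaf $H=\bigoplus_{j\geq0}H^{(j)}$ of graded $\Omega^*$-modules, with values in complexes, such that each $H^{(j)}$ is a descent theory and the map
$$H(A)\otimes_k\Omega^*_{k[t]}\longrightarrow H(A[t])$$
is an equivalence for all $A$.
\end{defn}

\begin{thm}\label{unique}
For every theory of Hodge type $H$ there is a natural equivalence
$$\DB^*(A)\otimes_kH(k)\ \simeq\ H(A)\ .$$
In particular, $\DB^*$ is the only theory of Hodge type whose value at $k$ is $k$, placed in weight and degree zero.
\end{thm}

\begin{proof}
On algebras of finite type $H$ is a cdh sheaf, by \ref{conseq}, and $\DB^*\otimes_kH(k)$ is the sheafification of $\Omega^*\otimes_kH(k)$. So the action $\Omega^*\otimes_kH(k)\to H$ extends to a map $\DB^*\otimes_kH(k)\to H$. By continuity this map is defined on all algebras.

Let $N$ be its cone. By \ref{DBtheory} and \ref{line}, $N$ is of Hodge type and $N(k)=0$. We prove that $N^{(j)}=0$ by induction on $j$, starting from $N^{(-1)}=0$. We have
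$$N^{(j)}(A[t])\ \simeq\ N^{(j)}(A)[t]\ \oplus\ N^{(j-1)}(A)[t]\,dt\ .$$
If $N^{(j-1)}=0$, then $N^{(j)}$ is linear. Since it vanishes at $k$, it vanishes on all smooth algebras by \ref{conseq}. These are the regular algebras, because $k$ is perfect. By \ref{transfer}, $N^{(j)}=0$.
\end{proof}

\begin{thm}[K\"unneth formula]\label{kunneth}
For all $k$-schemes $X$ and $Y$, the external product
$$\DB^*(X)\otimes_k\DB^*(Y)\longrightarrow\DB^*(X\times_kY)$$
is an equivalence.
\end{thm}

\begin{proof}
By Zariski descent we may assume that $X$ is affine and that $Y=\Spec B$. Let us check that $H(A)=\DB^*(A\otimes_kB)$ is of Hodge type. The first three axioms and the condition on $A[t]$ are inherited from $\DB^*$. To see (DT 4), apply \ref{excision} to the theory $\DB^j$ and the ideal $\q=\p\otimes_kB$ of $V\otimes_kB$, which satisfies $s\q=\q$.

Now $H(k)=\DB^*(B)$, and the equivalence of \ref{unique} is the external product.
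\end{proof}

Call a variety $X$ \emph{Du Bois} if $\OO_X\to\DB^0_X$ is an equivalence. The following is immediate from \ref{kunneth} and \ref{DBtheory}.

\begin{cor}
A product of Du Bois varieties over $k$ is Du Bois. If $R$ is a tensor product over $k$ of finitely many valuation rings, then $\DB^j(R)\simeq\Omega^j_R$ for all $j$.
\end{cor}

For $X$ of finite type, let $\RG_\cdh(X/W)$ be the derived $p$-completion of the cdh cohomology of the presheaf of derived crystalline cohomology over $W=W(k)$. The reduction modulo $p$ of that presheaf is derived de Rham cohomology \cite{Bh}.

\begin{cor}\label{crys}
For all $k$-schemes of finite type $X$ and $Y$, the external products give equivalences
\begin{align*}
\RG_\cdh(X,\Omega^\bullet)\otimes_k\RG_\cdh(Y,\Omega^\bullet)&\ \simeq\ \RG_\cdh(X\times_kY,\Omega^\bullet)\ ,\\
\RG_\cdh(X/W)\,\widehat\otimes_W\,\RG_\cdh(Y/W)&\ \simeq\ \RG_\cdh(X\times_kY/W)\ .
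\end{align*}
\end{cor}

\begin{proof}
The filtration of $\Omega^\bullet$ by its canonical truncations is exhaustive and multiplicative. By \ref{GR} ii), the inverse Cartier map identifies its $j$-th graded piece with $\Omega^j[-j]$ locally for the cdh topology, up to a Frobenius twist of $k$. This identification is multiplicative. So the first map is an equivalence on graded pieces by \ref{kunneth}, and hence an equivalence.

The second map can be tested modulo $p$. By \ref{GR} ii) and the conjugate filtration, derived de Rham cohomology agrees with $\Omega^\bullet$ on valuation rings. The cdh topos of a scheme of finite type over $k$ is hypercomplete \cite{EHIK}, so both presheaves have the same cdh cohomology. Thus the second map reduces to the first one.
\end{proof}

\appendix
\section{The affine line over a valuation ring}

\begin{prop}\label{appendix}
Let $V$ be a valuation ring over $k$. Then
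$$M^j(V)=\cone\big(\Omega^j_{V[t]}\to\DB^j(V[t])\big)$$
is zero for all $j$.
\end{prop}

\begin{proof}
\emph{Step 1. Reduction to rank one.} By continuity we may assume that $V$ has finite rank. If $V$ is a field, the result follows from \ref{DBtheory}. Let $\p$ be a nonzero prime which is not maximal. By (DT 4) and \ref{excision}, every $s\in V\setminus\p$ acts invertibly on the fibre of $M^j(V)\to M^j(V/\p)$. So this fibre is also that of $M^j(V_\p)\to M^j(\kappa(\p))$. By induction we may assume that $V$ has rank one.

Let $\m$, $\kappa$ and $K$ be the maximal ideal, the residue field and the fraction field of $V$, and fix $0\neq\varpi\in\m$. Let $\RZ$ be the Riemann--Zariski space of $V[t]$. Cohomology commutes with cofiltered limits of spectral spaces, and $\DB^j$ agrees with $\Omega^j$ on the local rings of $\RZ$. Therefore
\begin{equation}\label{limit}
\colim_Y\RG(Y,\Omega^j)\ \simeq\ \RG(\RZ,\Omega^j)\ \simeq\ \colim_Y\DB^j(Y)\ ,
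\end{equation}
where $Y$ runs over the blow-ups of \ref{RZ}.

\emph{Step 2. The discrete case.} Here $V[t]$ is regular of dimension two. So the iterated blow-ups of closed points are cofinal among the $Y$ \cite[Tag 0AHH]{St}. The functor $\RG(-,\Omega^j)$ sends the square of such a blow-up to a cartesian square. Indeed, this holds for $\bigwedge^jL_{-/k}$ and any regular immersion \cite[\S9.4]{BL}, and $\bigwedge^jL_{-/k}\simeq\Omega^j$ on regular $k$-schemes by Popescu's theorem.

The cone of $\RG(-,\Omega^j)\to\DB^j$ vanishes on the centre and on the exceptional curve, by \ref{DBtheory}. So it is unchanged by these blow-ups, and by \eqref{limit} it is zero.

From now on $V$ is not discrete, so $\m=\m^2$. It is enough to prove that $\kappa\otimes_VM^j(V)$ and $\m\otimes_VM^j(V)$ vanish.

\emph{Step 3. $\kappa\otimes_VM^j(V)=0$.} We claim that $\kappa\otimes_V\DB^j(A)\simeq\DB^j(A/\m A)$ for each $V$-algebra $A$. By \ref{points} we may assume that $A$ is a valuation ring. If $\varpi=0$ in $A$, the claim follows from $\kappa\otimes_V\kappa\simeq\kappa$. Otherwise $\Omega^j_A$ is flat over $V$, the ideal $\m A=\sqrt{\varpi A}$ is $A$ or a prime, and $d(\m A)\subset\m\Omega^1_A$ because $\m=\m^2$. This proves the claim. In the same way $\kappa\otimes_V\Omega^j_{V[t]}\simeq\Omega^j_{\kappa[t]}$. Hence $\kappa\otimes_VM^j(V)\simeq M^j(\kappa)=0$.

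\emph{Step 4. Reduction to $H^1(\RZ,\Omega^j)$.} By Gauss' lemma, each nonzero finitely generated ideal of $V[t]$ is the product of a principal ideal and an ideal containing a power of $\varpi$. So we may assume that each $Y$ is the blow-up of an ideal of the latter kind. The values of $\DB^j$ on the centre and on the exceptional divisor are then complexes of $\kappa$-modules, which are killed by $\m\otimes_V-$. By descent and \eqref{limit},
$$\m\otimes_V\DB^j(V[t])\ \simeq\ \m\otimes_V\RG(\RZ,\Omega^j)\ .$$

Each $Y$ is flat of finite type, hence of finite presentation, over $V$, with fibres of dimension one. So the fibres of $Y\to\Spec V[t]$ have dimension at most one. It follows that quasi-coherent sheaves on $Y$ have no cohomology in degrees $\geq2$ \cite[Tag 0E7D]{St}. In particular $H^i(\RZ,\Omega^j)=0$ for $i\geq2$.

Next we see that $H^0(\RZ,\Omega^j)=\Omega^j_{V[t]}$. By \ref{GR} ii), a section is a form in $\Omega^j_{K(t)}$ which is integral at all points of $\RZ$. The local rings of $K[t]$ show that it lies in $\Omega^j_{K[t]}$. Moreover $\Omega^j_{K[t]}/\Omega^j_{V[t]}=Q[t]$ for a $V$-module $Q$, and a polynomial with a unit coefficient is a nonzerodivisor on $Q[t]$. So a form which is integral at the valuation ring $V[t]_{\m[t]}$ lies in $\Omega^j_{V[t]}$.

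It remains to prove that $\m$ kills $H^1(\RZ,\Omega^j)$.

\emph{Step 5. The inverse Cartier map is injective on $H^1$.} On any $k$-scheme, put $B_1=d\Omega^{j-1}$ and define $B_{n+1}\supset B_1$ by $B_{n+1}/B_1=C^{-1}(B_n)$. Iteration gives maps $C^{-n}:\Omega^j\to\Omega^j/B_n$ with $C^{-n}(a\omega)=a^{p^n}C^{-n}(\omega)$. Let $Z_n/B_n$ be the image of $C^{-n}$, and $Z_0=\Omega^j$.

The Cartier isomorphism holds for the local rings of $\RZ$ by \ref{GR} ii). It holds for $V[t]$ too, since $\Omega^\bullet_{V[t]}=\Omega^\bullet_V\otimes_k\Omega^\bullet_{k[t]}$. For all these rings it follows, as in \cite[0.2.2]{Il}, that $C^{-n}$ is injective and that $Z_n/Z_{n+1}\simeq d\Omega^j$, naturally.

We have $H^0(\RZ,d\Omega^j)=d\Omega^j_{V[t]}$. Indeed, by Step 4 a section is a closed form on $V[t]$, whose class is $C^{-1}(\eta)$ for some $\eta$. The form is exact over $K(t)$, so $\eta$ vanishes over $K(t)$. Then $\eta=0$ by torsion-freeness.

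By induction on $n$ we deduce that $\Omega^j_{V[t]}\to H^0(\RZ,\Omega^j/Z_n)$ is onto. The exact sequence $0\to\Omega^j\to\Omega^j/B_n\to\Omega^j/Z_n\to0$ now shows that
$$C^{-n}:H^1(\RZ,\Omega^j)\longrightarrow H^1(\RZ,\Omega^j/B_n)$$
is injective.

\emph{Step 6.} Let $c\in H^1(Y,\Omega^j)$ for some $Y$. The sheaf $\Omega^j_Y$ has a finite filtration whose graded pieces are quotients of the sheaves $\Omega^a_V\otimes_V\Omega^{j-a}_{Y/V}$, and $\Omega^a_V$ is flat. The modules $H^1(Y,\Omega^{j-a}_{Y/V})$ are finitely generated over $V[t]$, because polynomial rings over $V$ are coherent \cite[I.8.1]{FK}. They vanish after inverting $\varpi$. As $H^1(Y,-)$ is right exact on quasi-coherent sheaves, some power $\varpi^b$ kills $H^1(Y,\Omega^j)$.

The sheaf $B_n$ is quasi-coherent on $Y$ through the $n$-th power of Frobenius, so $H^2(Y,B_n)=0$. Hence $C^{-n}(c)$ is the image of a class $c_n\in H^1(Y,\Omega^j)$. Given $a\in\m$, choose $n$ with $a^{p^n}\in\varpi^bV$. Then $C^{-n}(ac)$ is the image of $a^{p^n}c_n=0$. By Step 5, $ac$ vanishes in $H^1(\RZ,\Omega^j)$.
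\end{proof}

\end{document}
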